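# Weak selection cannot sustain coexistence in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of every small, finite-range, reflection-symmetric perturbation of a voter model on $\mathbb Z$ that keeps the two constant configurations absorbing. No monotonicity or duality is assumed. The interface between the two types is always tight. If its velocity is nonzero, one type takes over; if it is zero, the system clusters. This solves the open problem of proving noncoexistence and interface tightness for the Neuhauser–Pacala, rebellious and affine voter models. It also establishes the absorbing phase of parity-conserving branching annihilating random walks. For Lanchier's spatial games it describes the phase diagram near the neutral game, for every interaction range.

## 1. Introduction

### 1.1 The problem and previous results

In Lanchier's spatial game [La], each site of $\mathbb Z^d$ plays strategy $0$ or $1$. Let $f_j$ be the fraction of its neighbours within range $M$ that play $j$. A player of type $i$ has payoff $a_{i0}f_0+a_{i1}f_1$. A positive payoff is the rate at which she converts a random neighbour. A negative payoff is minus the rate at which she copies one. The *selfishness* of the two strategies is $a_1=a_{11}-a_{01}$ and $a_0=a_{00}-a_{10}$.

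The basic questions are when the strategies coexist, and which one wins otherwise. Lanchier conjectured that space replaces bistability by victory of the more selfish strategy. He also conjectured that, unless $d=M=1$, coexistence occurs in a thorn-shaped region whose tip is at $a_0=a_1=0$.

A constant nonzero payoff matrix gives the voter model. The choice $a_{00}=a_{11}=-1$, $a_{01}=-\alpha_0$, $a_{10}=-\alpha_1$ gives the Neuhauser–Pacala model [NP]. Two related models from [SS1] treat the types symmetrically:

- In the *affine* voter model, a $0$ flips at rate $\alpha f_1+(1-\alpha)1_{\{f_1>0\}}$.
- In the *rebellious* voter model on $\mathbb Z$, site $x$ flips at rate $\frac12\sum_{\pm}\big(\alpha1_{\{\eta(x)\ne\eta(x\pm1)\}}+(1-\alpha)1_{\{\eta(x\pm1)\ne\eta(x\pm2)\}}\big)$.

For $d\ge3$ there is a general theory of voter model perturbations [CP, CDP, Du]. In particular, the Neuhauser–Pacala model coexists when $\alpha_0=\alpha_1=\alpha$ is slightly below $1$. This is also true for $d=2$ [CMP].

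For $d=1$, coexistence is known when rare types have a *strong* advantage ([NP, Theorem 1], [SS1, Theorem 4], [La, Theorem 5]). Results in the other direction have needed special structure. They cover:

- nearest-neighbour spin systems, whose domain walls cannot multiply ([NP], [La, Theorem 4]);
- linear, swapping and biased voter models [CD, Su, SS2, SSY], and certain threshold models [ALM];
- games in which one type has an advantage that can be detected by comparison or block arguments ([La, Theorems 1–3]).

In general, walls branch as well as annihilate. Physicists predict that weak branching leaves the system in an absorbing phase, which ends at the "parity-conserving" phase transition [GKT, CT]. Simulations agree [SV]. Sturm and Swart posed the problem as Question Q4 of [SS1]. Swart [Sw] showed that strong interface tightness would imply noncoexistence for the symmetric Neuhauser–Pacala and affine models with $M\ge2$, and for the rebellious model. He wrote: "It is an open problem to prove either noncoexistence or interface tightness for any of these models for any $\alpha<1$." The tightness problem is listed again in [SSY, §1.4].

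We prove both statements, for a class that contains all these models.

### 1.2 Results

Fix $R\ge1$. A *rule* $c$ assigns a rate $c(w,w')\ge0$ to each pair of distinct words $w,w'\in\{0,1\}^{2R+1}$ that agree in their first letter and in their last letter. For every $x\in\mathbb Z$, the word $\eta[x]=\eta|_{[x-R,x+R]}$ is replaced by $w'$ at rate $c(\eta[x],w')$. We require that:

- $c(w,w')=0$ when $w$ is constant;
- $c(w,w')$ is unchanged when both words are reversed.

Rules carry the maximum norm $|\cdot|$. Fix a symmetric probability kernel $p$ on $[-R,R]\setminus\{0\}$ with $p(1)>0$. Let $c^0$ be the voter rule, under which $x$ flips at rate $\sum_yp(y-x)1_{\{\eta(y)\ne\eta(x)\}}$.

A *wall* of $\eta$ is an integer $x$ with $\eta(x)\neq\eta(x+1)$. The *interface* is the set of walls of the process started from $H=1_{\{x\le0\}}$. It is *tight* if it is positive recurrent modulo translations. It is *strongly tight* if, in addition, the stationary number of walls has finite mean. A type *takes over* if every site eventually has that type forever.

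**Theorem 1.** *There is a ball $U$ around $c^0$ such that, for every rule $c\in U$, the interface is tight and its two ends have a common almost sure velocity $v(c)$. Moreover:*

1. *If $v(c)>0$, then from every initial configuration, almost surely, either the process hits the all-$0$ state or type $1$ takes over. Takeover has positive probability if there is initially a $1$, and probability one if there are infinitely many.*
2. *If $v(c)<0$, the same holds with the types exchanged.*
3. *If $v(c)=0$, as it is for every type-symmetric rule, then every finite population of either type dies out almost surely. The interface is strongly tight and converges to Brownian motion under diffusive scaling. There is a $C$ such that for all $\delta>0$,*
$$\limsup_{t\to\infty}\ \sup_\eta P_\eta\big(\eta_t\text{ is not constant on }[-\delta\sqrt t,\delta\sqrt t]\big)\le C\delta .$$

*In every case, all invariant laws are concentrated on the two constant configurations.*

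The next theorem identifies the winner. Call a difference $e$ of rules *admissible* if it vanishes wherever $c^0$ does. Let $\pi$ be the stationary law of the voter interface and let $\#w$ be the number of ones in $w$. Put
$$D_e(\eta)=\sum_{x,w'}e(\eta[x],w')\,(\#w'-\#\eta[x]),\qquad \ell(e)=\pi(D_e).$$

**Theorem 2.** *For each $\delta>0$ there is a ball $U_\delta\subset U$ around $c^0$ with the following property. Suppose that $c,c'\in U_\delta$, that $e=c'-c$ is admissible, and that $\ell(e)\ge\delta|e|>0$. Then $v(c)\ge0$ implies $v(c')>0$.*

Thus, near $c^0$, a line in such a direction contains at most one rule with $v=0$. One such direction is the voter rule restricted to flips $0\to1$. So, outside a Lebesgue-null set of nearby rules, one type wins from every nondegenerate product measure.

**Corollary 3.**

(a) *Conclusion 3 of Theorem 1 holds on $\mathbb Z$ for the rebellious voter model, and for the symmetric Neuhauser–Pacala and affine models of any range, for all $\alpha<1$ close enough to $1$.*

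(b) *Let particles on $\mathbb Z$ perform simple random walks and annihilate in pairs on contact. At rate $\beta$, let a particle at $x$ place offspring on $x+B$. Here $B$ is a uniformly bounded random set of even cardinality with reflection-symmetric law. For small $\beta$, every finite even population dies out, and the only invariant law is the empty state.*

Together with the coexistence results above, this proves that the rebellious voter model and the Neuhauser–Pacala model with $M\geq2$ have a nontrivial phase transition.

**Corollary 4.** *Fix $M$ and $\delta>0$. Consider Lanchier's game on $\mathbb Z$ with $a_{ij}=a+g_{ij}$, where $a=\pm1$ and $|g|=\max|g_{ij}|$ is sufficiently small.*

(a) *The strategies do not coexist.*

(b) *If $a_1-a_0\ge\delta|g|>0$, strategy $1$ takes over from every configuration with infinitely many ones.*

(c) *If $a_{10}=a_{01}$ or $a_{11}=a_{00}$, then $v$ has exactly the sign of $a_1-a_0$. In particular, for the Neuhauser–Pacala model near $(1,1)$, the boundary between the two takeover phases is exactly $\alpha_0=\alpha_1$.*

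So, in one dimension, Lanchier's prediction of the winner is correct to first order. However, the coexistence region does not reach the neutral game, whatever the range.

Our neighbourhoods are not explicit, and we do not prove that the transition occurs at a single critical value.

### 1.3 Method

Three Brownian motions avoid each other up to spatial scale $L$ with probability of order $L^{-3}$. A wall has order $L^2$ chances to branch while it travels distance $L$. Since $3>2$, branching should disappear at large scales. This heuristic is known [CT, SV]. The difficulty is to control repeated branching and arbitrarily dense groups of walls.

We do this by induction on scales. Three estimates at all smaller scales force the system, from any initial state, to resemble annihilating Brownian motions at the next scale. Those satisfy the same estimates with room to spare, so there can be no first scale at which the estimates fail. This use of compactness is in the spirit of Avellaneda and Lin [AL].

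## 2. Preliminaries

Let $n_I(\eta)$ be the number of walls in $I$, and $n(\eta)$ the total number. Let $\rho(\eta)$ be the supremum of the walls, with $\sup\emptyset=-\infty$, and write $\rho_t=\rho(\eta_t)$. Call $\eta$ *finite* if $n(\eta)<\infty$, and *odd* or *even* according to the parity of $n(\eta)$. Define
$$\tau=\inf\{t:n(\eta_t)\le1\},\qquad\theta_L=L^2\wedge\inf\{t:\eta_t\text{ has a wall outside }[-L,L]\}.$$

All rules lie in a ball so small that each positive rate of $c^0$ keeps at least half its value. We construct the processes from independent Poisson clocks indexed by $(x,w,w')$. We use four elementary facts and their mirror images.

**(F1)** A transition acts within $2R$ sites of an existing wall and preserves parity. In particular, the upward jumps of $\rho_t$ have size at most $2R$ and bounded rate.

**(F2)** Split the walls into consecutive groups. Run one process from each group, keeping the types adjacent to that group. Until two groups come within $2R$ sites of each other, the union of their walls is the wall set of the full process. This holds pathwise if the same clocks are used, and in law if the groups are run independently.

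**(F3)** The law of the process in a bounded space-time box is continuous in $c$ in total variation, uniformly in the initial state. This follows from finite speed of propagation.

**(F4)** Suppose $P_\eta(\sup_{t\le L^2}\rho_t>AL)\le1/4$ whenever $\rho(\eta)\le0$. By the strong Markov property, this supremum exceeds $j(AL+2R)$ with probability at most $4^{-j}$. Likewise, if $P_\eta(\int_0^{L^2}n_{[0,L]}\,dt>NL^2)\le1/4$ for all $\eta$, then the integral exceeds $jNL^2$ with probability at most $4^{-j}$.

**Cycles.** Start from $H$ and let $\zeta=\inf\{t\ge1:n(\eta_t)=1\}$. Let $\Delta$ be the position of the wall at time $\zeta$, and put
$$J=\int_0^\zeta n(\eta_t)\,dt,\qquad S=\sqrt\zeta\ \vee\ \sup\{|x|:x\text{ is a wall at some time }t\le\zeta\}.$$
Successive cycles are i.i.d., and tightness is equivalent to $E\zeta<\infty$. In that case the stationary mean number of walls is $EJ/E\zeta$. Also, by (F1), the largest displacement in a cycle has finite mean, so both ends of the interface have velocity $v=E\Delta/E\zeta$.

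**Annihilating Brownian motions.** Take finitely many particles in $\mathbb R$ and colour the complementary intervals alternately $0$ and $1$. The particles move as independent Brownian motions of variance $\sigma^2>0$ and annihilate on meeting. A particle has drift $b$ if colour $1$ is on its left, and drift $-b$ otherwise. Let $X_t$ be the set of particles at time $t$.

**Lemma 5.** *The following hold for every finite initial state, with $C$ depending only on $\sigma$.*

(a) *The displacement of the rightmost particle is bounded above by a Brownian motion of variance $\sigma^2$. Its drift is $-b$ if the colour at $+\infty$ is $1$, and $b$ otherwise.*

(b) $E\int_0^1|X_t\cap[0,1]|\,dt\le C$.

(c) *If $b=0$, then $P(X_t\cap I\ne\emptyset)\le C|I|/\sqrt t$ for every interval $I$.*

(d) *Let $K$ be large, $|b|\le1/K$, $X_0\subset[-2,2]$ and $t_K=K^{11/6}$. Let $G$ be the event that $|X_{t_K}|\le1$ and no particle leaves $(-K/4,K/4)$ by time $t_K+1$. Then $P(G^c)\le CK^{-11/4}$ if $|X_0|$ is odd, and $P(G^c)\le CK^{-11/12}$ if it is even.*

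*Proof.* (a) The rightmost position always has the stated drift, and it jumps only to the left.

(b) Exchanging colours, assume $b\ge0$. Let $\phi=1/\cosh$, and let $Y_t$ be the integral of $\phi$ over the region of colour $1$. With alternating signs $\epsilon_j$, Itô's formula gives
$$dY=\sigma\sum_j\epsilon_j\phi(X^j)\,dB^j+b\sum_j\phi(X^j)\,dt+\frac{\sigma^2}2\sum_j\epsilon_j\phi'(X^j)\,dt .$$
The last sum has absolute value at most $\|\phi''\|_1$, and $0\le Y\le\|\phi\|_1$. Applying Itô's formula to $Y^2$ yields
$$\sigma^2E\int_0^1\sum_j\phi(X_t^j)^2\,dt\le\|\phi\|_1^2+\sigma^2\|\phi\|_1\|\phi''\|_1 .$$

(c) For $b=0$, $X_t$ consists of the particles of odd mass in a coalescing system. By Arratia's duality [Ar], the probability that a coalescing system occupies $I$ at time $t$ is at most the probability that two Brownian motions started at the ends of $I$ have not met by time $t$.

(d) By (a), leaving the interval has probability at most $C\exp(-K^{1/6}/C)$. On the event of not leaving by time $t_K$, the length of colour $1$ inside the interval changes by at most $K/2$. The Girsanov density at time $t_K$ with respect to $b=0$ is then at most $\exp(|b|K/(2\sigma^2))\le C$. So it suffices to bound $P(|X_{t}|\ge2)$ for $b=0$ and $t=t_K$.

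Use the coalescing system started from $x_1<\dots<x_n$. In the even case, survival requires that the paths from $x_1$ and $x_n$ have not met. This has probability at most $Ct^{-1/2}$.

In the odd case, at least three particles must remain. Then for some $j$, no two of the paths from $x_j,x_{j+1},x_n$ have met. Three Brownian motions from $x<y<z$ in $[-2,2]$ avoid each other up to time $t\geq1$ with probability at most
$$C(y-x)(z-y)(z-x)\,t^{-3/2}.$$
Indeed, by the Karlin–McGregor formula [KM], this probability is the restriction of a smooth antisymmetric function of $(x,y,z)/\sqrt t$. Summing over $j$ and using $\sum_j(x_{j+1}-x_j)\le4$ gives $Ct^{-3/2}$. ∎

## 3. Diffusive sequences

Consider rules $c_i$ and lengths $\lambda_i\to\infty$. **In this section, space is measured in units of $\lambda_i$ and time in units of $\lambda_i^2$.** Call the sequence *diffusive with parameters* $(\sigma,b,\nu)$, where $\sigma>0$ and $\nu<\infty$, if the following hold.

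**(D1)** Starting from $H$, the leftmost and rightmost walls converge jointly in law, locally uniformly, to the same process $\sigma B_t+bt$. Also $\int_0^tn(\eta_s)\,ds\to\nu t$ in probability for each $t$.

**(D2)** For any sequence of finite initial states whose wall sets have diameter tending to $0$, we have $\tau\to0$ in probability.

**(D3)** There is a $C_*$ such that, for each sufficiently small fixed $h>0$ and all large $i$,
$$\sup_{\rho(\eta)\le0}E_\eta\sup_{t\le h^2}(\rho_t)_+^2\le C_*h^2,\qquad\sup_\eta E_\eta\int_0^{h^2}n_{[0,h]}(\eta_t)\,dt\le C_*h^2 .$$

Our aim is to deduce estimates for arbitrary initial states with constants that **do not depend on $C_*$**.

Let $\Gamma^i$ be the closure of the space-time set of walls, and let $\mu^i(I\times[s,t])=\int_s^tn_I(\eta_u)\,du$. We use the local Hausdorff (Fell) topology for closed sets and the vague topology for measures.

**Lemma 6.** *Take a diffusive sequence. Suppose the initial walls form $k$ nonempty groups that shrink to points $z_1<\dots<z_k$, and that the types on either side of each group do not depend on $i$. Let $X$ be annihilating Brownian motions with parameters $(\sigma,b)$, started from the locations of the odd groups with the induced colouring. Then $(\Gamma^i,\mu^i)$ converges in law to $(\Gamma,\nu\mu)$. Here $\Gamma$ is the closed space-time trace of $X$ together with the points $(z_j,0)$, and $\mu$ is the occupation measure of $X$.*

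*Proof.* We use induction on $k$. If $k=1$, then $\tau\to0$ by (D2). By (D3) with $h\downarrow0$, the walls stay within $o(1)$ of $z_1$ until time $\tau$, and $\int_0^\tau n\,dt\to0$, in probability. An even group has now vanished. An odd group has become a single wall, to which (D1) or its mirror image applies.

For $k>1$, run the groups independently. By (F2), this describes the full process until the first time $\kappa_i$ at which two groups come within $2R$ lattice sites. The even groups vanish in time $o(1)$, and the odd groups converge to independent Brownian motions.

Let $\kappa\le\infty$ be the first meeting time of those motions. If $\kappa<\infty$, then almost surely only two of them meet, and they cross immediately afterwards. Hence $\kappa_i\to\kappa$, jointly with the paths. When $\kappa<\infty$, the walls at time $\kappa_i$ form fewer than $k$ groups shrinking to distinct points, and the colliding pair forms an even group. The strong Markov property and the induction hypothesis finish the proof. ∎

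Any sequence of states with boundedly many walls, all in a fixed bounded interval, has a subsequence to which Lemma 6 applies. The next lemma reduces arbitrary states to these.

**Lemma 7.** *Take a diffusive sequence, and fix $T,\delta>0$ and a small $h>0$. There are $q$ and $W\geq T$ such that, for all large $i$ and every initial state, the following hold with probability at least $1-\delta$.*

- *The time $s=\inf\{t:n_{[-W,W]}(\eta_t)\le q\}$ is at most $h^2$.*
- *Let $\xi_s$ agree with $\eta_s$ on $[-W,W]$ and have no walls outside this interval, and run $\xi$ with the same clocks as $\eta$. Then $\xi=\eta$ on $[-T,T]\times[s,s+T]$.*

*Proof.* Take $q=aW$, with $W$ a large multiple of $4$. By (D3) and Markov's inequality, $P(s>h^2)\le3C_*/(ah)$. Choose $a$, independently of $W$, to make this at most $\delta/2$. Condition on the past at time $s$, and reset that time to $0$.

*Most shells always contain gaps.* Consider the shells $\{j\le|x|\le j+1\}$ for $W/2\le j<W$. Along any subsequence as in Lemma 6, the limiting trace of $\xi$ lies in the union of at most $aW$ paths, each constant or Brownian with drift $\pm b$. By time $T+1$, each path comes within distance $1$ of a number of shells whose mean is bounded independently of $W$.

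So there is an $m$, independent of $W$, such that with probability at least $1-\delta/8$, at most $W/4$ shells are approached by more than $m$ paths. Put $g=1/(4m+4)$. It follows that, for large $i$ and uniformly in $\xi_0$, the following event has probability at least $1-\delta/4$:

> $\mathcal E$: there are $W/4$ shells in which, at every time $t\le T$, both halves of the shell contain an interval of length $2g$ free of walls of $\xi_t$.

*Gaps delay disagreements.* By (D3) and (F2), there is a $u>0$, independent of $W$, with the following property for large $i$. Whatever lies outside it, a wall-free interval of length $g$ keeps its middle third wall-free for time $u$ with probability at least $7/8$.

Let $s_j$ be the first time that $\eta$ and $\xi$ disagree in $[-j,j]$. Call $j$ *blocking* if $s_{j+1}\le T$ and, at time $s_{j+1}$, both halves of shell $j$ contain an interval of length $2g$ free of walls of $\xi$.

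A new disagreement appears within $2R$ sites of an old one. So for blocking $j$, at time $s_{j+1}$ the two processes share a wall-free interval of length $g$ in each half of the shell, and they agree between these intervals. With conditional probability at least $1/2$, both middle thirds stay wall-free in both processes for time $u$. No disagreement can cross them meanwhile, so $s_j\ge s_{j+1}+u$.

At most $T/u+1$ such delays can begin by time $T$. Hence the expected number of blocking indices is at most $2(T/u+1)$.

Take $W\ge2T$. If $\mathcal E$ holds and a disagreement reaches $[-T,T]$ by time $T$, then at least $W/4$ indices are blocking. This has probability at most $8(T/u+1)/W$, which is below $\delta/4$ for large $W$. ∎

**Proposition 8.** *Take a diffusive sequence. Each bound below holds for $\limsup_i\sup_\eta$ of its left side, the supremum being over the indicated states. The constant $C$ depends only on $\sigma$.*

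(a) *For $\rho(\eta)\le0$ and $x>1$:* $\ P_\eta(\sup_{t\le1}\rho_t>x)\le P(1+|b|+\sigma\sup_{t\le1}B_t\ge x)$.

(b) *For all $\eta$ and $y>1$:* $\ P_\eta(\int_0^1n_{[0,1]}\,dt>y)\le C\nu/(y-1)$.

(c) *Let $K$ be large, depending on $\sigma$, and let $|b|\le1/K$. For $\eta$ with all walls in $[-1,1]$: $P_\eta(\tau>\theta_{K/2})$ is at most $CK^{-11/4}$ if $\eta$ is odd, and at most $CK^{-11/12}$ if $\eta$ is even.*

(d) *If $b>0$, there is a $T$ such that, for $\eta$ equal to $1$ on $(0,\infty)$:* $\ E_\eta[\rho_T\vee(-1)]\le-3/4$.

(e) *If $b=0$, then for all $\eta$ and $y>0$:* $\ P_\eta(n_{[-y,y]}(\eta_1)>0)\le Cy$.

*Proof.* Each part uses the same reduction. Apply Lemma 7 with a large enough box, and condition on the past at time $s$. To bound a probability for $\xi$ uniformly in its starting state, choose nearly worst starting states and pass to a subsequence as in Lemma 6. In an almost surely convergent version, every compact set missed by $\Gamma$ is eventually missed by $\Gamma^i$. After letting $i\to\infty$, let $\delta,h\to0$.

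(a) By (D3), $\rho_t\le1$ up to time $h^2$, except with probability $C_*h^2$. A later passage above $x$ puts a wall of $\xi$ in $[x,x+1]$. Apply Lemma 5(a).

(b) The integral over $[0,h^2]$ has mean at most $2C_*h$, so it exceeds $1$ with probability at most $2C_*h$. For the integral from $s$ to $s+1$, use the convergence of $\mu^i$, Lemma 5(b) and Markov's inequality.

(c) Except with probability $2C_*h^2$, the walls stay in $[-2,2]$ up to time $h^2$. In that case $\xi=\eta$. On the event $G$ of Lemma 5(d), the walls stay in $[-K/2,K/2]$ until time $s+t_K+1$, and at time $s+t_K$ their diameter is $o(1)$. By (D2) and the Markov property, $\tau\le s+t_K+1<K^2/4$, apart from an event of vanishing probability.

(d) Fix $T$. By (D3), the Markov property and the triangle inequality, $\sup_{t\le T}(\rho_t)_+$ is bounded in $L^2$, uniformly in $\eta$ and large $i$. So, at an arbitrarily small cost in probability, it stays in the box of Lemma 7. Arguing as in (a), for each real $x$,
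$$\limsup_i\sup_\eta P_\eta(\rho_T>x)\le P(1+\sigma B_T-bT\ge x).$$
The $L^2$ bound allows us to integrate over $x>-1$. This gives the upper bound $-1+E(2+\sigma B_T-bT)_+$, which is below $-3/4$ for large $T$.

(e) Pass to a further subsequence along which the remaining time $1-s\in[1/2,1]$ converges, and apply Lemma 5(c). ∎

## 4. The voter model

We return to unscaled units. We need two published facts about the voter rule $c^0$.

- Its interface is tight (Cox and Durrett [CD]).
- Under diffusive scaling, the two ends of its interface converge in law, locally uniformly, to the same driftless Brownian motion, of variance $\sigma_0^2>0$ (Newman, Ravishankar and Sun [NRS]; Belhaouari, Mountford, Sun and Valle [BMSV]).

**Lemma 9.** *Let $\nu_0=E_{c^0}J/E_{c^0}\zeta$. For every $\lambda_i\to\infty$, the sequence $(c^0,\lambda_i)$ is diffusive with parameters $(\sigma_0,0,\nu_0)$.*

*Proof.* (D3): Suppose $\rho(\eta)\le0$. By type symmetry we may assume $\eta\le H$. Monotonicity then bounds $\rho_t$ by the right end of the interface. The invariance principle and (F4) give the first estimate. Duality with coalescing random walks gives $P_\eta(\eta_t(x)\ne\eta_t(x+1))\le Ct^{-1/2}$ for every $\eta$, which gives the second.

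(D1): By the renewal theorem, $t^{-1}\int_0^tn\,ds\to\nu_0$ almost surely. These variables are tight by (D3), so $\nu_0<\infty$. The rest of (D1) is the cited invariance principle.

(D2): A state whose walls have diameter $y$ differs at no more than $y+1$ sites from a state with at most one wall. Couple the two processes with the usual voter arrows. Their disagreements are contained in the voter model started from those sites. The size of that model is a symmetric nearest-neighbour walk, jumping at rate at least $2p(1)$ until it hits $0$. So the two processes have merged by time $t$, except with probability $C(y+1)/\sqrt t$.

In the even case this suffices. In the odd case, the comparison process completes a cycle during $[t,2t]$ with probability tending to $1$. Take $y=o(\lambda_i)$ and $t=\delta\lambda_i^2$, with $\delta>0$ arbitrary. ∎

## 5. Induction on scales

Given constants $A,N$ and an integer $K\geq2$, call a rule *good at scale $L$* if the following hold.

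**(G1)** $P_\eta(\sup_{t\le L^2}\rho_t>AL)\le1/4$ whenever $\rho(\eta)\le0$.

**(G2)** $P_\eta(\int_0^{L^2}n_{[0,L]}\,dt>NL^2)\le1/4$ for every $\eta$.

**(G3)** If all walls of $\eta$ lie in $[-L,L]$, then $P_\eta(\tau>\theta_{KL/2})$ is at most $K^{-5/2}$ for odd $\eta$, and at most $1/2$ for even $\eta$.

Fix $K,A,N$ so large that the bounds in Proposition 8(a)–(c), for $\sigma=\sigma_0$, $\nu=\nu_0$ and $|b|\le1/K$, are at most half of those required in (G1)–(G3). This is possible because $11/4>5/2$, and because those bounds do not involve $C_*$. We obtain:

> $(\ast)$ If $(c_i,\lambda_i)$ is diffusive with parameters $(\sigma_0,b,\nu_0)$ and $|b|\le1/K$, then $c_i$ is good at scale $\lambda_i$ for large $i$, with strict inequalities for the suprema over $\eta$.

By Lemma 9, there is an integer $L_0\ge4R$ such that $c^0$ is good, with strict inequalities, at every scale $L\ge L_0$. Put $L_k=K^kL_0$. By (F3), for each fixed $k$, all rules close enough to $c^0$ are good at $L_0,\dots,L_k$.

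From now on, constants may depend on $p,R,K,A,N,L_0$. Define
$$m(c,L)=E_c[\Delta;\,S\le L],\qquad m_k(c)=m(c,L_k),\qquad J_k=\int_0^{\zeta\wedge\theta_{L_k}}n(\eta_t)\,dt .$$
Each $m_k$ is continuous in $c$. By reflection symmetry, exchanging the two types changes the sign of $m$. In particular $m(c^0,L)=0$.

**Lemma 10.** *Suppose $c$ is good at $L_j$ for all $j<k$. Let $j\le l\le k$. If all walls of $\eta$ lie in $[-L_j,L_j]$, then*
$$P_\eta(\tau\ge\theta_{L_l})\le\begin{cases}(L_j/L_l)^{5/2},&\eta\text{ odd},\\ 2^{-(l-j)},&\eta\text{ even}.\end{cases}\tag{1}$$
*Moreover, with $C$ independent of $c$ and $k$,*
$$P(S>y)\le Cy^{-5/2}\quad(1\le y\le L_k),\qquad E[J_k-J_j]\le CL_j^{-1/2}.\tag{2}$$

*Proof.* Apply (G3) successively at $L_j,\dots,L_{l-1}$, restarting at each stopping time $\theta$. By (F1), the stage that begins at scale $L_r$ ends with all walls in $[-L_{r+1},L_{r+1}]$. The stages take total time at most $L_l^2/3$. This proves (1).

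Let $Y$ be the largest distance of a wall from $0$ during the first unit of time of a cycle. By (F1), $Y$ has uniformly exponential tails. The same staging argument bounds the conditional probability of $S>L_l$ by $C((Y+1)/L_l)^{5/2}$. Taking expectations gives the first part of (2).

For $r<k$, the difference $J_{r+1}-J_r$ vanishes unless the cycle is unfinished at time $\theta_{L_r}$. That event has probability at most $CL_r^{-5/2}$. Cover the remaining space-time region by $O(K^3)$ boxes of size $L_r\times L_r^2$, and apply (G2) and (F4). This gives $E[J_{r+1}-J_r]\le CL_r^{-5/2}L_r^2$. Now sum over $r$. ∎

**Lemma 11.** *Let $c_i\to c$, where $P_c(\zeta<\infty)=1$, and let $\lambda_i\to\infty$. Suppose that $c_i$ is good at every $L_j<\lambda_i$, and that $\lambda_i\,m(c_i,\lambda_i)\to\beta\in\mathbb R$. Then $(c_i,\lambda_i)$ is diffusive, with*
$$\sigma^2=\frac{E_c\Delta^2}{E_c\zeta},\qquad b=\frac{\beta}{E_c\zeta},\qquad\nu=\frac{E_cJ}{E_c\zeta}.$$

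*Proof.* For (D3), let $h<1/K$ and use (G1), (G2) and (F4) at the smallest scale $L_j\ge h\lambda_i$. Property (D2) follows from (1).

For (D1), fix $T$ and $\delta\in(0,1]$. Since $\zeta\ge1$, at most $T\lambda_i^2+1$ cycles begin by time $T\lambda_i^2$. By (2), the probability that one of them has $S>\delta\lambda_i$ is
$$O(\lambda_i^2\lambda_i^{-5/2})\to0 .$$
So we may condition each cycle on $S\le\lambda_i$. Also, all walls stay within $o(\lambda_i)$ of the starting point of the current cycle, in probability.

Under the conditioned laws, $\Delta^2$ and $\zeta$ are bounded by $S^2$, so they are uniformly integrable by (2). The same holds for $J$. Indeed, for each fixed $j$ it is at most the bounded variable $J_j$ plus a variable of mean at most $CL_j^{-1/2}$.

By (F3) and $P_c(\zeta<\infty)=1$, the law of $(\Delta,\zeta,J)$ converges to its law under $c$. Hence the means of $\Delta^2$, $\zeta$ and $J$ converge to their finite values under $c$. The mean of $\Delta$ is $(\beta+o(1))/\lambda_i$. Donsker's theorem and the weak law of large numbers for triangular arrays now give (D1). Finally, $\sigma>0$ because $P_c(\Delta=1)>0$. ∎

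Applying Lemma 11 to the constant sequence $c^0$ and comparing with Lemma 9 shows that $\sigma_0^2=E_{c^0}\Delta^2/E_{c^0}\zeta$. So whenever $c_i\to c^0$ in Lemma 11, we have $\sigma=\sigma_0$ and $\nu=\nu_0$.

Define
$$\mathcal D_k=\{c:\ |m_j(c)|\le1/L_{j+1}\text{ for all }0\le j<k\}.$$
These are the rules whose drift is still small, relative to diffusion, at every scale below $L_k$.

**Proposition 12.** *There is a ball $U$ around $c^0$ such that the following hold for all $k$ and all $c\in U\cap\mathcal D_k$.*

(a) *The rule $c$ is good at $L_j$ for every $j<k$.*

(b) *If $m_k(c)>1/L_{k+1}$, there is a $t_*>0$ such that*
$$E_\eta[\rho_{t_*}\vee(-L_k)]\le-L_k/2\quad\text{whenever }\eta=1\text{ on }(0,\infty).\tag{3}$$

*Proof.* (a) Suppose there are counterexamples $c_i\to c^0$. Let $\lambda_i=L_{k_i}$ be the first scale at which $c_i$ is not good. Then $k_i\to\infty$, and $\lambda_i|m_{k_i}(c_i)|\le1/K$. By Lemma 11 and $E\zeta\ge1$, a subsequence is diffusive with parameters $(\sigma_0,b,\nu_0)$, where $|b|\le1/K$. This contradicts $(\ast)$.

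(b) Suppose there are counterexamples $(c_i,k_i)$ with $c_i\to c^0$. Then $k_i\to\infty$, because each $m_j$ is continuous and vanishes at $c^0$. Writing $k=k_i$, part (a) and (2) give
$$1/K<L_km_k\le L_k|m_{k-1}|+L_k^2P(S>L_{k-1})\le1+o(1).$$
By Lemma 11, a subsequence of $(c_i,L_{k_i})$ is diffusive with $b>0$. Proposition 8(d) then gives (3) for large $i$, a contradiction. ∎

## 6. Proof of Theorem 1

Call $c\in U$ *neutral* if it lies in every $\mathcal D_k$. Otherwise there is a first $k$ with $|m_k(c)|>1/L_{k+1}$, and we call $c$ *positive* or *negative* according to the sign of $m_k(c)$. We show that these three cases are $v=0$, $v>0$ and $v<0$.

### Neutral rules

By Proposition 12(a), a neutral rule is good at every scale $L_k$. By (1), every even configuration becomes constant almost surely, so finite populations die out. By (2), $E\zeta<\infty$ and $EJ<\infty$, which is strong tightness. Also $E\Delta=\lim m_k=0$, so $v=0$.

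It follows from (2) that
$$\lambda|m(c,\lambda)|\le\lambda E[S;S>\lambda]\le C\lambda^{-1/2}.$$
By Lemma 11, $(c,\lambda_i)$ is diffusive with $b=0$ for every $\lambda_i\to\infty$. Property (D1) is the invariance principle, and Proposition 8(e) is the clustering estimate.

### Positive rules

Here constants may depend on $c$.

**Zeros retreat linearly.** Let $\eta=1$ on $(0,\infty)$. With $t_*$ from (3), put $Y_0=0$ and $Y_{j+1}=\rho_{(j+1)t_*}\vee(Y_j-L_k)$. The increments are at least $-L_k$. By (3) their conditional means are at most $-L_k/2$, and by (F1) they have uniformly exponential upper tails.

So $\exp(\gamma(Y_j+2ajt_*))$ is a supermartingale for suitable $a,\gamma>0$. Use (F1) between the times $jt_*$, sum over $j$, and decrease $\gamma$. This gives, uniformly in such $\eta$,
$$P_\eta(\rho_t>y-at\text{ for some }t\ge u)\le Ce^{-\gamma(y+u)}\qquad(y,u\ge0).\tag{4}$$
Fix an integer $y$ with $Ce^{-\gamma y}\le1/4$.

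**Takeover.** Call $(x,s)$ *fertile* if, for all $t\ge s+1$, we have $\eta_t=1$ within distance $a(t-s-1)$ of $x$.

Suppose $\eta_s(x)=1$. With conditional probability at least some $2\epsilon>0$, nearest-neighbour voter moves make every site within $y+2R$ of $x$ equal to $1$ at time $s+1$. Split the walls at that time into those to the left and those to the right of $x$. Apply (4) and its mirror image to the two groups. With probability at least $1/2$, neither group ever crosses its linear boundary. In that case they never interact, and by (F2) the point $(x,s)$ is fertile. Call this procedure an *attempt*.

Thus, as long as a $1$ is present, the conditional probability that a fertile point exists is at least $\epsilon$. By Lévy's zero-one law, almost surely either a fertile point exists or the process hits the all-$0$ state. The latter is impossible when there are infinitely many ones. This proves conclusion 1.

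**Tightness.** Start from $H$, so that $\rho_s$ is the position of the rightmost $1$. In a time interval of length $u^2$, make $u$ attempts from the rightmost $1$, spaced $u$ apart.

Given the past, each attempt has probability at least $\epsilon$ of not failing before the next begins. By (4), it has probability at most $Ce^{-\gamma u}$ of failing later than that. So the interval contains a time $s$ with $(\rho_s,s)$ fertile, except with probability exponentially small in $u$. By (F1), with a similar exceptional probability, the upward jumps of $\rho$ in the interval total at most $C_1u^2$.

Let $t=\sum_{u\le u_1}u^2$. Going backwards from $t$, divide $[0,t]$ into intervals $I_1,\dots,I_{u_1}$, where $I_u$ has length $u^2$. Choose $u_0$ large, independently of $u_1$. With probability at least $3/4$, every $I_u$ with $u\ge u_0$ contains a fertile time $s_u$ and obeys the bound on upward jumps.

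On this event, for $u>u_0$ we have $\rho_{s_{u-1}}\le\rho_{s_u}+2C_1u^2$. Also $\eta_t=1$ within distance
$$a\big((u-1)^3/3-1\big)\ge2C_1u^2$$
of $\rho_{s_u}$. So if $\eta_t=1$ on $(-\infty,\rho_{s_u}]$, then $\eta_t=1$ on $(-\infty,\rho_{s_{u-1}}]$.

By the mirror image of (4), $\eta_t=1$ on $(-\infty,at-y]$ with probability at least $3/4$. For large $u_1$ this half-line contains $\rho_{s_{u_1}}\le C_1u_1^2$, which starts the induction. Hence, with probability at least $1/2$, there is no wall to the left of $\rho_{s_{u_0}}$ at time $t$.

Since $t-s_{u_0}$ is bounded, (F1) shows that with probability at least $1/4$ the interface at time $t$ has diameter at most a constant. From there it reaches a single wall in unit time with probability bounded below. Therefore $\limsup_tP(n(\eta_t)=1)>0$, which is positive recurrence. The mirror image of (4) gives $v\ge a>0$.

Negative rules are handled by exchanging the types. In all three cases, $P_\eta(\eta_t(x)\ne\eta_t(x+1))\to0$ for every $\eta$ and $x$. So every invariant law is concentrated on the constant configurations. ∎

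## 7. Proof of Theorem 2

Let $e$ be admissible. The rates that $e$ changes are bounded away from zero on $U$. The derivative of the log-likelihood in direction $e$ is the martingale
$$Z_t=\sum_{\text{transitions }w\to w'\text{ by time }t}\frac{e(w,w')}{c(w,w')}-\int_0^t\sum_{x,w'}e(\eta_s[x],w')\,ds ,$$
and $\langle Z\rangle_t\le C|e|^2\int_0^tn(\eta_s)\,ds$.

Up to time $\zeta\wedge\theta_{L_{j+1}}$, the process is a finite-state chain run for a bounded time, so we may differentiate under the expectation. For $c\in U\cap\mathcal D_k$ and $j<k$, Cauchy–Schwarz and (2) give
$$|\partial_e(m_{j+1}-m_j)|\le C|e|\,E[\Delta^2;L_j<S\le L_{j+1}]^{1/2}\,(EJ_{j+1})^{1/2}\le C|e|L_j^{-1/4}.\tag{5}$$

Under $c^0$, the mass $Q_t=\sum_x(\eta_t(x)-H(x))$ is a martingale with $Q_\zeta=\Delta$ and $d\langle Q,Z\rangle_t=D_e(\eta_t)\,dt$. Since $EJ<\infty$, both $Q$ and $Z$, stopped at $\zeta$, are bounded in $L^2$. Hence
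$$\lim_{j\to\infty}\partial_em_j(c^0)=E[Q_\zeta Z_\zeta]=E\int_0^\zeta D_e(\eta_t)\,dt=\ell(e)\,E\zeta .\tag{6}$$

Choose $j_0$ so that the right sides of (5), summed over $j\ge j_0$, total at most $\delta|e|/4$. Then choose a ball $U_\delta\subset U\cap\mathcal D_{j_0}$ on which $\partial_em_{j_0}$ differs from its value at $c^0$ by at most $\delta|e|/4$, for all admissible $e$. If $\ell(e)\ge\delta|e|$, then (5), (6) and $E\zeta\ge1$ give
$$\partial_em_k\ge\delta|e|/4\quad\text{on }U_\delta\cap\mathcal D_k,\text{ for every }k\ge j_0.\tag{7}$$

Now let $e=c'-c$, and suppose that $v(c)\ge0\ge v(c')$. We claim that the segment $[c,c']$ lies in $\mathcal D_k$ for all $k\geq j_0$. This is true for $k=j_0$. If it is true for $k$, then $m_k$ increases along the segment, by (7). Since $c$ is not negative and $c'$ is not positive,
$$-1/L_{k+1}\le m_k(c)\le m_k(c')\le1/L_{k+1}.$$
So the segment lies in $\mathcal D_{k+1}$, which proves the claim. But then (7) gives $\delta|e|/4\le2/L_{k+1}$ for all $k\geq j_0$, which is impossible. ∎

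## 8. Proofs of the corollaries

*Corollary 3.* The models in (a) are type-symmetric rules that tend to a voter rule as $\alpha\to1$.

In (b), regard the particles as walls. Annihilating simple random walks are the walls of the nearest-neighbour voter model. Adding an even set of walls modulo $2$ amounts to flipping a bounded set of sites. Assign half the branching rate of a wall to the window centred at each of its two adjacent sites. For large $R$ this gives a type-symmetric, reflection-symmetric rule within $O(\beta)$ of the voter rule. Apply Theorem 1. ∎

*Corollary 4.* Take $R=2M$, and let $p$ be uniform on the $2M$ neighbours. For small $g$ the rule is $c^0+e$, where $e$ is linear in $g$. It is admissible, because a site can flip only if a neighbour disagrees with it. Part (a) follows from Theorem 1.

Let $f=f(x)$ be the fraction of neighbours that disagree with $x$. For either sign of $a$,
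$$D_e(\eta)=\sum_{x:\eta(x)=1}f\big(g_{11}(1-f)+g_{10}f\big)-\sum_{x:\eta(x)=0}f\big(g_{00}(1-f)+g_{01}f\big).$$

Under the voter rule, $x$ flips at rate $f(x)$, and the flip changes the number of disagreeing neighbour pairs by $2M(1-2f(x))$. The net change over a cycle is zero. Since $EJ<\infty$, optional stopping gives $\pi(\sum_xf(1-2f))=0$. Hence
$$\pi\Big(\sum_xf(1-f)\Big)=\pi\Big(\sum_xf^2\Big)=:2\kappa>0 .$$
The law $\pi$ is invariant under reflection combined with exchange of types, so each type contributes half of each sum. Therefore
$$\ell(e)=\kappa\,(g_{11}+g_{10}-g_{00}-g_{01})=\kappa\,(a_1-a_0).$$

Part (b) is Theorem 2 with $c=c^0$. In (c), the game differs in at most one entry from a type-symmetric game, which has $v=0$. Apply Theorem 2 to this pair of games, exchanging the types if $a_1<a_0$. ∎
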